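# Superrigidity with target Out(H): torsion and rank one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guirardel, Horbez and Lécureux proved that cocycles from products of higher rank simple groups to Out(H) are cohomologous to cocycles with finite image when H is a torsion-free hyperbolic group. We prove this for every hyperbolic group H, and we allow rank one factors under an ergodicity condition. By a different method, we show that every homomorphism from a lattice in Sp(n,1), n ≥ 2, or in F₄⁻²⁰ to Out(F_N) has finite image.

## 1. Introduction

Call a Borel cocycle with values in a countable group *finite* if it is cohomologous to a cocycle with values in a finite subgroup. We write p.m.p. for a measure-preserving action on a standard probability space.

### Known results

Let G be a product of connected higher rank simple algebraic groups over local fields, or a lattice in such a product. Guirardel, Horbez and Lécureux [GHL, Theorem 1] proved that every cocycle G × X → Out(H) over an ergodic p.m.p. action is finite when H is a *torsion-free* hyperbolic group. They use a theorem on free products [GHL, Theorem 9.3] in which nontrivial elements of the factors must have amenable centralizers. That hypothesis can fail in the presence of torsion. Derimay [De] extended these results to Kazhdan lattices of higher rank Euclidean buildings, again for torsion-free H.

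Homomorphisms from higher rank lattices were treated by Kaimanovich–Masur and Farb–Masur [KM, FM] for mapping class groups, by Bridson–Wade [BW] for Out(F_N), and by Guirardel–Horbez [Hae, Appendix] for torsion-free hyperbolic H. These results do not cover the rank one Kazhdan groups Sp(n,1) and F₄⁻²⁰. For example, [BW] requires that no normal subgroup of the source maps onto ℤ, while rank one lattices have nontrivial free normal subgroups. Yeung [Ye] stated the rank one result for mapping class groups, using harmonic maps. I know of no earlier result of this kind for Out(F_N).

### New results

Let $G=G_1\times\dots\times G_n$, where each $G_i$ is one of the following:

- the group of rational points of a connected almost simple algebraic group of rank at least 2 over a local field;
- a connected simple real Lie group of real rank one with finite centre.

Let $G_T$ be the product of the factors with property (T). It contains all the higher rank factors. Put $G^{(i)}=\prod_{j\ne i}G_j$.

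Call a p.m.p. action of G *admissible* if $G_T$ acts ergodically and $G^{(i)}$ acts ergodically for each rank one factor $G_i$. When all factors have higher rank, this just means ergodic. Another example is an action of Sp(2,1) × SL₂(ℝ) in which both factors are ergodic.

**Theorem A.** *Let H be any hyperbolic group. Every cocycle G × X → Out(H) over an admissible action is finite. The same holds for every p.m.p. action of a lattice in G whose induced G-action is admissible.*

This contains [GHL, Theorem 1]. We do not assume that H is virtually torsion-free. The proof also removes the centralizer hypothesis from the theorem on free products, leaving a necessary and sufficient condition (Theorem 3.1).

The condition on rank one factors cannot be omitted. If H is a cocompact lattice in such a factor $G_i$, then H/Z(H) embeds in Out(H ∗ ℤ). This gives a cocycle over $G_i/H$ that is not finite. For Out(F_N), however, there is rigidity even in rank one.

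Say that a finitely generated group Γ has *property (V)* if $H^1(\Gamma';W)=0$ for every finite index subgroup Γ′ and every finite-dimensional complex representation W of Γ′.

**Theorem B.** *Let H be a hyperbolic group that is one-ended or acts properly and cocompactly on a CAT(0) cube complex. If Γ has (V), then every homomorphism Γ → Out(H) has finite image.*

The targets include Out(F_N), and hence the mapping class groups of punctured surfaces, as well as those of closed surfaces.

**Corollary C.** *Let Γ be a lattice in a noncompact connected semisimple real Lie group L with finite centre and property (T), for example Sp(n,1) with n ≥ 2, or F₄⁻²⁰. Let H be as in Theorem B. Then every homomorphism Γ → Out(H) has finite image. Moreover, every Out(H)-valued cocycle is finite over each of the following actions: L on L/Γ, a Bernoulli action of Γ, and a free ergodic profinite action of Γ.*

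I do not prove that Out(F_N)-valued cocycles over *arbitrary* ergodic actions of Sp(n,1) are finite.

Sections 2–4 prove Theorem A, and Section 5 proves Theorem B and Corollary C. Statement numbers in [GHL] and [BGH] refer to the arXiv versions.

## 2. A criterion for cocycle rigidity

Fix G as above. Call a countable group Λ *rigid* if every Λ-valued cocycle over every admissible G-action is finite.

Let c: G × X → Λ be a cocycle over an admissible action, and let Y be a standard Borel Λ-space. Then G acts on classes of measurable maps X → Y by
$$(gf)(gx)=c(g,x)f(x).$$
An *L-map* is a map fixed by the subgroup L ≤ G.

For a countable Λ-set D, let P(D) be the set of its nonempty finite subsets. The skew product action on X × D gives a continuous unitary representation of G on $L^2(X\times D)$.

We use two standard facts about a closed subgroup L that is ergodic on X.

- An L-map X → D exists if and only if $c|_L$ is cohomologous into the stabilizer of a point of D.
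- An L-map X → P(D) exists if and only if $L^2(X\times D)$ has a nonzero L-invariant vector ξ. Given ξ, take the set where $|\xi(x,\cdot)|$ is maximal.

**Lemma 2.1.** *Let M be $G_T$, or $G^{(i)}$ with $G_i$ of rank one. Every M-map from X to a countable Λ-set D is a G-map.*

*Proof.* Since M is ergodic, two M-maps agree almost everywhere or differ almost everywhere. So the indicator functions of their graphs form an orthonormal subset of $L^2(X\times D)$. The connected group G/M permutes this discrete set continuously, hence trivially. ∎

**Lemma 2.2.** *Suppose measurable maps $m_j:X\to\mathrm{Prob}(D)$ satisfy $\|m_j(gx)-c(g,x)m_j(x)\|_1\to0$ for every g and almost every x. Then there is a G-map X → P(D).*

*Proof.* By dominated convergence, the unit vectors $\xi_j=\sqrt{m_j}$ satisfy $\langle g\xi_j,\xi_j\rangle\to1$ for each g. By Raikov's theorem on positive definite functions, the convergence is uniform on compact sets. Property (T) gives a nonzero $G_T$-invariant vector. Now apply Lemma 2.1. ∎

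**Lemma 2.3.** *Amenable groups are rigid. Rigidity passes to subgroups, finite index overgroups and extensions.*

*Proof.* For amenable Λ, apply Lemma 2.2 with D = Λ and with $m_j$ the uniform measures on Følner sets.

A cocycle is finite exactly when it has a G-map to a countable set with finite stabilizers. This gives the statement about subgroups.

Suppose Λ′ has finite index in Λ and is rigid. Let X′ be a G-ergodic component of X × Λ/Λ′. Each group M from Lemma 2.1 has finitely many ergodic components on X′, and the connected group G/M fixes each of them. So X′ is admissible. The lifted cocycle is cohomologous into Λ′, so there is a G-map X′ → Λ/F with F finite. Taking images of the finite fibres of X′ → X gives a G-map X → P(Λ/F). Hence c is finite.

Finally, suppose Λ′ is normal and both Λ′ and Λ/Λ′ are rigid. Then c is cohomologous into the preimage of a finite subgroup of Λ/Λ′, and the previous paragraph applies. ∎

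Write $\Delta^{(3)}$ for the space of triples of distinct points of Δ.

**Proposition 2.4.** *Let D be a nonempty countable Λ-set, Ω a nonempty compact metrizable space on which Λ acts by homeomorphisms, and Δ a standard Borel Λ-space. Suppose there are equivariant Borel maps*
$$\theta:\Omega\to\Delta\sqcup P(D),\qquad b:\Delta^{(3)}\to P(D).$$
*Assume also one of the following.*

1. *The action on Δ is universally amenable.*
2. *There are Borel maps $\mu_j:\Delta\to\mathrm{Prob}(D)$ with $\|\mu_j(\lambda\delta)-\lambda\mu_j(\delta)\|_1\to0$ for all λ and δ.*

*Then every Λ-valued cocycle over an admissible action has a G-map X → P(D).*

Case (1) is the "geometric rigidity" of [GHL]. Case (2) allows nonamenable stabilizers in Δ. In place of the Bader–Furman Weyl group argument used in [GHL], we use maximal boundary maps, an idea that goes back to Adams [Ad].

*Proof.* Suppose there is no such map. Call a closed subgroup L ≤ G *escaping* if it has no nonzero invariant vector in $L^2(X\times P(D))$. Taking unions maps P(P(D)) to P(D), so G is escaping.

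**Step 1: maximal maps.** Let L be escaping and let ν: X → Prob(Δ) be an L-map. The measures $b_*(\nu_x^{\otimes3}|_{\Delta^{(3)}})$ have mass at most 1. Their square roots form an L-invariant vector, which must vanish. So almost every $\nu_x$ is carried by at most two points.

Let $\mathcal M_L$ be the set of L-maps from X to the space of subsets of Δ with one or two elements. Given $f_1,f_2,\ldots\in\mathcal M_L$, apply the preceding observation to
$$\nu_x=\sum_j2^{-j}\,(\text{uniform measure on }f_j(x)).$$
It shows that $\bigcup_j f_j\in\mathcal M_L$. If $\mathcal M_L$ is nonempty, take such a union along a sequence for which $\int|f_j(x)|\,dx$ tends to its supremum. This union is the largest element $f_L$ of $\mathcal M_L$. The normalizer of L permutes $\mathcal M_L$ and preserves inclusion, so it fixes $f_L$.

**Step 2: singular tori are escaping.** Let $S=\prod S_i$ be a product of maximal split tori. For a rank one factor we take $S_i\cong\mathbb R$. For each root α of a factor, let $S_\alpha=\ker\alpha\le S$. It centralizes the root subgroup $U_\alpha$.

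We use the following facts [Mar, I.2.3 and II.3]. The root subgroups of $G_i$ generate a closed normal cocompact subgroup $G_i^+$. In a unitary representation, a vector fixed by an element of $S_i$ generating an unbounded subgroup is fixed by $G_i^+$.

If ξ ≠ 0 were invariant under $G^+=\prod G_i^+$, averaging |ξ| over $G/G^+$ would give a nonzero G-invariant vector. So $G^+$ is escaping.

Let α be a root of $G_i$, and suppose ξ ≠ 0 is $S_\alpha$-invariant. Then ξ is $G_j^+$-invariant for all j ≠ i. If $G_i$ has higher rank, then $S_\alpha\cap S_i$ contains a nontrivial split torus, so ξ is also $G_i^+$-invariant. This is impossible. If $G_i$ has rank one, averaging |ξ| gives a nonzero $G^{(i)}$-invariant vector, and Lemma 2.1 gives a contradiction. So every $S_\alpha$ is escaping, and hence so is S.

**Step 3: a G-map to the boundary.** The measurable maps X → Prob(Ω) form a weak-∗ compact convex subset of $L^1(X,C(\Omega))^*$. Since S is abelian, the Markov–Kakutani theorem gives an S-map in this set. Push it forward by θ. The resulting measures give no mass to P(D), because S is escaping. By Step 1, $\mathcal M_S$ is nonempty.

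For each α we have $f_S\subseteq f_{S_\alpha}$. Since S normalizes $S_\alpha$, the map $f_{S_\alpha}$ is an S-map, so $f_S=f_{S_\alpha}$. Therefore every $U_\alpha$ fixes $f_S$, and $\mathcal M_{G^+}$ is nonempty. As $G^+$ is normal, $f=f_{G^+}$ is a G-map.

**Step 4: conclusion.** In case (2), let $m_j(x)$ be the average of $\mu_j(\delta)$ over δ ∈ f(x). Lemma 2.2 gives a contradiction.

In case (1), |f(x)| is constant by ergodicity, and the action on unordered pairs in Δ is also universally amenable [GHL, proof of Theorem 4.17]. We use the Spatzier–Zimmer lemma [GHL, Lemma 4.16]: a cocycle over an ergodic p.m.p. action of a Kazhdan group is finite if it has an equivariant map to a universally amenable space. So $c|_{G_T}$ is finite and has a $G_T$-map to P(D). Lemma 2.1 gives a contradiction. ∎

**Lemma 2.5.** *If L is a subgroup of a hyperbolic group H, then L and L/Z(L) are rigid.*

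*Proof.* The group H satisfies Proposition 2.4(1) with D = H, Δ = ∂H and Ω = H ∪ ∂H [GHL, §4.3]. So H and its subgroups are rigid.

If Z(L) is infinite, it contains an element of infinite order, so L is virtually cyclic. If Z = Z(L) is finite, its normalizer $N_H(Z)$ is quasiconvex, because it contains the centralizer of Z with finite index [BrH, III.Γ.4]. So L/Z lies in the hyperbolic group $N_H(Z)/Z$. ∎

## 3. Free products and one-ended groups

Let $H=H_1*\dots*H_p*F_r$, with each $H_i$ nontrivial and countable, and put $\mathcal F=\{H_1,\dots,H_p\}$. Let $\mathrm{Out}(H,\mathcal F^{(t)})$ consist of the outer classes of automorphisms that agree on each $H_i$ with an inner automorphism of H.

**Theorem 3.1.** *If every $H_i/Z(H_i)$ is rigid, then $\mathrm{Out}(H,\mathcal F^{(t)})$ is rigid. The converse holds unless $H=H_1$.*

*Proof.* Put $\Lambda=\mathrm{Out}(H,\mathcal F^{(t)})$. For the converse, extending inner automorphisms of $H_i$ by the identity on the other factors embeds $H_i/Z(H_i)$ in Λ.

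For the direct statement we follow the induction of [GHL, Theorem 9.3] on (p+r, r), ordered lexicographically. If (p+r, r) ≤ (2,1), then Λ is finite, or is $H_1/Z(H_1)\times H_2/Z(H_2)$, or contains $(H_1\times H_1)/Z(H_1)$ with index two. These groups are rigid by Lemma 2.3.

Otherwise, let:

- D be the set of conjugacy classes of proper free factors of $(H,\mathcal F)$;
- Ω be the compactified relative Outer space, and $\mathbb P\mathcal{AT}\subset\Omega$ the Borel set of arational trees;
- Δ be the boundary of the relative free factor graph.

The following three results hold with no hypothesis on centralizers.

(a) Maps θ and b as in Proposition 2.4 exist, and θ maps $\mathbb P\mathcal{AT}$ onto Δ [GHL, Corollary 8.3 and proof of Proposition 9.7].

(b) Each fibre of $\mathbb P\mathcal{AT}\to\Delta$ contains a canonical nonempty finite set, its ergometric trees. A sequence of Borel self-maps of $\mathbb P\mathcal{AT}$ enumerates the ergometric trees in the fibre of each point [GHL, Lemma 7.5].

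(c) Let Simp be the countable set of simplices of relative Outer space. There are Borel maps $\nu_j:\mathbb P\mathcal{AT}\to\mathrm{Prob}(\mathrm{Simp})$ with $\|\nu_j(\lambda T)-\lambda\nu_j(T)\|_1\to0$ for all λ and T [BGH, Theorem 1.8].

A simplex equivariantly determines a nonempty finite subset of D, namely the proper free factors that are vertex groups of its collapses. Spreading the mass of each simplex uniformly over this subset turns $\nu_j$ into a map to Prob(D). Now average over the ergometric trees in each fibre. The result is Borel by (b) and constant on fibres, so it descends to a Borel map $\mu_j$ on Δ. These maps satisfy condition (2) of Proposition 2.4.

Thus every cocycle is cohomologous into a group that virtually fixes the conjugacy class of a proper free factor A. By Lemma 2.3, it suffices to show that the stabilizer of this class is rigid.

This stabilizer is an extension with kernel $\mathrm{Out}(H,\mathcal F'^{(t)})$ and quotient $\mathrm{Out}(A,\mathcal F|_A^{(t)})$. Here $\mathcal F'$ consists of A and the factors not conjugate into A. Both decompositions have smaller complexity [GHL, proof of Theorem 9.3]. To apply the induction hypothesis, we only need A/Z(A) to be rigid.

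Either A ≅ ℤ, or A is a centreless free product of a free group and conjugates of some of the $H_i$. In the second case A maps to the direct product of those $H_i$ with free kernel. Each $H_i$ is rigid by Lemma 2.3. The kernel embeds in $F_2$, so it is rigid by Lemma 2.5. Hence A is rigid. ∎

In particular Out(F_N) is rigid.

Now let Σ be a closed orientable surface of genus at least 2. The group Out(π₁Σ) satisfies Proposition 2.4(1), with D the set of isotopy classes of essential simple closed curves [GHL, Proposition 9.2]. Cutting along a curve gives the following standard fact:

(∗) *The stabilizer of a curve has a finite index subgroup that maps, with cyclic kernel, to a product of one or two groups of the form Out(F_N).*

So Out(π₁Σ) is rigid. The next two lemmas are used for both main theorems.

**Lemma 3.2.** *Let K be a centreless characteristic subgroup of finite index in a group H. Then some subgroup B ≤ Out(K) maps to Out(H) with finite kernel and finite index image.*

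*Proof.* Let Aut⁰(H) be the finite index subgroup of Aut(H) acting trivially on H/K. If α ∈ Aut⁰(H) is the identity on K, then each $h^{-1}\alpha(h)$ lies in K and centralizes K, so α = id. Thus Aut⁰(H) embeds in Aut(K). Take B = Aut⁰(H)/Inn(K). ∎

**Lemma 3.3.** *Let 𝒞 be a class of countable groups closed under subgroups, extensions and finite index overgroups. Suppose 𝒞 contains the abelian groups, all Out(F_N), and all Out(π₁Σ) as above. Then 𝒞 contains Out(H) for every hyperbolic group H that is virtually free or one-ended.*

*Proof.* If H is virtually cyclic, Out(H) is finite. If H is otherwise virtually free, or virtually π₁Σ, apply Lemma 3.2 with K a free or orientable surface group. Since Out(K) is virtually torsion-free, a finite index subgroup of Out(H) embeds in Out(K).

In the remaining case we use [Le, Theorem 5.1], which allows torsion. A finite index subgroup of Out(H) maps with virtually abelian kernel to a finite product of groups Out(Q). The groups Q are the hanging Fuchsian vertex groups of the JSJ splitting, and they are finitely generated and virtually free. ∎

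## 4. Proof of Theorem A

The statement for lattices follows from the statement for G. Indeed, for a cocycle Γ × Y → Λ, the representation attached to the induced cocycle is induced from $L^2(Y\times\Lambda)$. If the former has a nonzero invariant vector, so does the latter.

So we must show that Out(H) is rigid for every hyperbolic group H. By Dunwoody's accessibility theorem, H is the fundamental group of a finite graph of groups with finite edge groups and finite or one-ended vertex groups. Choose such a graph with the fewest edges, and induct on that number. By Lemma 3.3 we may assume that there is an edge and that H is not virtually free.

### Step 1: canonical vertex groups

Let k be the least order of an edge group. Every vertex group has order greater than k. Indeed, at a vertex whose group has order k, an incident edge that is not a loop could be contracted, contrary to minimality. If all incident edges were loops, H would be virtually free.

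Collapse all edges whose group has order greater than k. Let T be the resulting Bass–Serre tree and V its vertex set. All edge stabilizers of T have order k. Each vertex stabilizer $H_v$ fixes only v, so it is its own normalizer. It is quasiconvex, hence hyperbolic, and has a decomposition with fewer edges. By induction $\mathrm{Out}(H_v)$ is rigid.

We claim that $H_v$ fixes a vertex in every H-tree T′ (without inversions) whose edge stabilizers have order at most k. Each original vertex group is finite or one-ended and has order greater than k, so it fixes a unique vertex of T′. Two such groups joined by a collapsed edge share a subgroup of order greater than k, so they fix the same vertex. Thus the equivariant map to T′ from the vertices of the subtree collapsed to v is constant. This proves the claim.

So the $H_v$ are exactly the maximal subgroups of order greater than k that fix a vertex in every such T′. In particular Aut(H) permutes them. A finite index subgroup of Out(H) therefore maps to $\prod_{v\in V/H}\mathrm{Out}(H_v)$. Let O be the kernel. Its representatives agree on each $H_v$ with an inner automorphism of H. It suffices to show that O is rigid.

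### Step 2: normalizers of edge groups

Let ℰ be the set of edge stabilizers of T. For E ∈ ℰ, put $N_E=N_H(E)$. As in Lemma 2.5, $N_E$ and $N_E/E$ are hyperbolic.

Every edge of the fixed subtree $T^E$ has stabilizer exactly E. Two edges of $T^E$ in the same H-orbit therefore lie in the same $N_E$-orbit. So $N_E/E$ acts cocompactly on $T^E$ with trivial edge stabilizers. It is thus the free product of a finitely generated free group and a finite family $\mathcal F_E$ of groups of the form $(H_v\cap N_E)/E$. By Lemma 2.5 and Theorem 3.1, $\mathrm{Out}(N_E/E,\mathcal F_E^{(t)})$ is rigid.

Since E lies in a vertex group, each element of O has a representative α with α(E) = E. Restriction defines homomorphisms $O\to\mathrm{Out}(N_E)$ and $O\to\mathrm{Out}(N_E/E)$. If $v\in T^E$ and α is conjugation by h on $H_v$, then $hEh^{-1}=E$, so $h\in N_E$. Hence the second homomorphism takes values in the rigid group $\mathrm{Out}(N_E/E,\mathcal F_E^{(t)})$.

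Only finitely many automorphisms of $N_E$ preserve E and induce the identity on $N_E/E$, because $N_E$ is finitely generated and E is finite. So the image of O in $\mathrm{Out}(N_E)$ is also rigid.

It remains to treat the kernel O′ of $O\to\prod_{E\in\mathcal E/H}\mathrm{Out}(N_E)$. Its representatives agree with an inner automorphism on every $H_v$ and on every $N_E$.

### Step 3: twists

Form the graph with vertex set W = V ⊔ ℰ and an edge (v,E) whenever $E\le H_v$. It is connected and has finitely many H-orbits of edges. This is a version of the tree of cylinders [GL]. Write $H_w$ for the stabilizer of w ∈ W, so that $H_E=N_E$.

Following [Le, §4], we record the conjugating elements. Let $\widetilde O$ be the set of pairs (α,a), with α ∈ Aut(H) and a: W → H, such that
$$\alpha(x)=a_wxa_w^{-1}\quad(x\in H_w),\qquad a_{hw}=\alpha(h)a_wh^{-1}\quad(h\in H).$$
It is a group under
$$(\alpha,a)(\beta,b)=\bigl(\alpha\beta,\ w\mapsto\alpha(b_w)a_w\bigr).$$
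It maps onto O′: choose $a_w$ on orbit representatives and extend by the second formula. Let J be the kernel of this map.

For an edge ε = (v,E), put $z_\varepsilon(\alpha,a)=a_v^{-1}a_E$. This element centralizes $H_v\cap N_E$, which contains E. In particular it lies in $N_E$. Consequently
$$z_\varepsilon\bigl((\alpha,a)(\beta,b)\bigr)=a_v^{-1}\,\alpha(b_v^{-1}b_E)\,a_E=a_v^{-1}a_E\,b_v^{-1}b_E .$$
So $z_\varepsilon$ is a homomorphism. Let $L_\varepsilon\le H$ be its image. We also have $z_{h\varepsilon}=hz_\varepsilon h^{-1}$. Let $z=(z_\varepsilon)$, with ε running over finitely many orbit representatives.

If (α,a) ∈ ker z, then a is constant by connectedness, and the second formula shows that α is inner. So ker z ⊆ J, and $O'\cong z(\widetilde O)/z(J)$.

We claim that $z_\varepsilon(J)$ is central in $L_\varepsilon$. The pair consisting of conjugation by h and the constant function h lies in ker z. So it suffices to consider pairs (id, a). For such a pair:

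- $a_E$ centralizes $N_E$, which contains $L_\varepsilon$.
- $a_v$ centralizes $H_v$. It therefore lies in $H_v\cap N_E$, which $L_\varepsilon$ centralizes.

This proves the claim. Hence O′ maps with abelian kernel to $\prod_\varepsilon L_\varepsilon/Z(L_\varepsilon)$. By Lemmas 2.3 and 2.5, O′ is rigid. This proves Theorem A. ∎

## 5. Proof of Theorem B

Property (V) passes to finite index subgroups. By the inflation–restriction sequence, it also passes to quotients and to extensions with finite kernel.

A group with (V) does not map onto ℤ. So all its homomorphisms to residually torsion-free nilpotent groups are trivial. Its finite-dimensional complex representations are semisimple, since $\mathrm{Ext}^1(W,W')=H^1(\Gamma;\mathrm{Hom}(W,W'))$.

We first show that (V) forces certain traces to be constant. We then find a finite cover of a mapping torus in which such a trace is not constant.

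### 5.1. Constant traces

The next lemma uses the standard formal linearization argument; compare [CG].

**Lemma 5.1.** *Let a group Γ with (V) act holomorphically on a complex manifold Y and on a holomorphic vector bundle ℬ over Y. Suppose Γ fixes a point p. Let U ⊂ ℂ be open and connected, and let γ: U → Y be holomorphic with p ∈ γ(U). If g ∈ Γ fixes γ(U) pointwise, then $s\mapsto\mathrm{tr}(g\mid\mathcal B_{\gamma(s)})$ is constant.*

*Proof.* Fix m ≥ 0. The m-jets at p of holomorphic sections form a finite-dimensional Γ-module. By semisimplicity, its evaluation map onto $\mathcal B_p$ has an equivariant section.

Use this section to lift a basis of $\mathcal B_p$, and represent the resulting jets by local sections $\sigma_i$. They form a local frame. If A is the matrix of g on $\mathcal B_p$, then $g\sigma_i-\sum_jA_{ji}\sigma_j$ has zero m-jet at p.

Choose $s_*$ with $\gamma(s_*)=p$. In this frame, the matrix of g on $\mathcal B_{\gamma(s)}$ is $A+O(|s-s_*|^{m+1})$. So the trace is $\mathrm{tr}A+O(|s-s_*|^{m+1})$ for every m. Being holomorphic, it is constant. ∎

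In this section, a *fibre group* is a finitely generated free group or a closed orientable surface group with negative Euler characteristic. Finite index subgroups of fibre groups are fibre groups.

Let K be a fibre group with Euler characteristic −d, and put $Y_K=\mathrm{Hom}(K,\mathbb C^\times)\setminus\{1\}$. For $\chi\in Y_K$ we have $H^0(K;\chi)=H^2(K;\chi)=0$, using Poincaré duality in the surface case. So $\dim H^1(K;\chi)=d$.

A 1-cocycle is determined by its values on generators, subject to linear equations that are holomorphic in χ. Cocycles and coboundaries thus form holomorphic vector bundles over $Y_K$, of ranks d+1 and 1. Let ℋ be the quotient bundle, with fibres $H^1(K;\chi)$.

The group Aut(K) acts holomorphically on ℋ by $(\chi,u)\mapsto(\chi\circ\alpha^{-1},u\circ\alpha^{-1})$. For k ∈ K, the identity
$$u(k^{-1}xk)=\chi(k)^{-1}\bigl(u(x)+(\chi(x)-1)u(k)\bigr)$$
shows that conjugation by k acts on $\mathcal H_\chi$ as the scalar $\chi(k)^{-1}$. Inner automorphisms therefore act trivially on
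$$\mathcal B_K=\mathcal H^{\otimes d}\otimes(\det\mathcal H)^{*}.$$
So Out(K) acts on $\mathcal B_K$. If α fixes χ, then
$$\mathrm{tr}\bigl(\alpha\mid(\mathcal B_K)_\chi\bigr)=\frac{\mathrm{tr}(\alpha\mid\mathcal H_\chi)^d}{\det(\alpha\mid\mathcal H_\chi)}.\tag{1}$$

### 5.2. Facts about mapping tori

Let K be a fibre group. Let φ ∈ Out(K) be fully irreducible if K is free, and pseudo-Anosov otherwise. Put $\pi=K\rtimes_\varphi\mathbb Z$.

Then π is either a torsion-free hyperbolic group or the fundamental group of a cusped finite volume hyperbolic 3-manifold. For surfaces this is Thurston's theorem. For free groups, either φ is atoroidal and π is hyperbolic [Br], or φ is induced by a pseudo-Anosov map of a surface with boundary [BeH, Theorem 4.1].

In all these cases π is virtually compact special [Ag, HaW, Wi]. It follows that π has a finite index subgroup $\pi_0$ all of whose finite index subgroups π′ have the following properties.

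**(S1)** π′ is conjugacy separable.

**(S2)** For each g ≠ 1 in π′, there is k ∈ π′ such that g and k freely generate a free group that is a retract of a finite index subgroup of π′.

For (S1), take $\pi_0$ compact special and a virtual retract of a right-angled Artin group [HW]. Such groups are hereditarily conjugacy separable [Mi].

For (S2) in the hyperbolic case, [Ar, Theorem 1] gives k ≠ 1 such that ⟨g,k⟩ = ⟨g⟩ ∗ ⟨k⟩ is quasiconvex. Quasiconvex subgroups of hyperbolic compact special groups are virtual retracts [HW].

In the cusped case, take $\pi_0$ orientable. Choose a disc in the sphere at infinity that is disjoint from its nontrivial ⟨g⟩-translates. Let k be a high power of a loxodromic element of π′ with both fixed points inside this disc. By Klein combination, ⟨g,k⟩ is free of rank two and geometrically finite. Geometrically finite subgroups of π′ are virtual retracts [CDW, Theorem 1.3].

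### 5.3. A nonconstant trace

The use of finite covers to prevent cancellation in twisted Lefschetz numbers comes from Hadari [Had] and Liu [Liu].

**Proposition 5.2.** *With K and φ as in §5.2, no subgroup Γ ≤ Out(K) containing φ has (V).*

*Proof.* Let $\widetilde\Gamma\le\mathrm{Aut}(K)$ be the preimage of Γ. Identify K with Inn(K), and π with the preimage of ⟨φ⟩.

**Step 1: the Lefschetz formula.** Write $\pi_0=K_1\rtimes\langle t_0\rangle$, where $K_1=K\cap\pi_0$. The Lefschetz number of $t_0^m$ on $H^*(K_1;\mathbb C)$ has the form $\sum_\lambda e_\lambda\lambda^m$, with distinct nonzero λ. The sum of the integers $e_\lambda$ is the Euler characteristic of $K_1$, which is nonzero. By the Vandermonde determinant, the Lefschetz number is nonzero for some m ≥ 1. Put $t=t_0^m$ and $\pi_1=K_1\rtimes\langle t\rangle$.

Let π′ be a finite index subgroup of $\pi_1$ with $K_1\pi'=\pi_1$, and let W be a finite-dimensional π′-module. The group $\pi'/(K\cap\pi')=\pi_1/K_1$ is generated by the image $\bar t$ of t, and it acts on $H^*(K\cap\pi';W)$. Define
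$$\mathcal L(\pi',W)=\sum_i(-1)^i\,\mathrm{tr}\bigl(\bar t\mid H^i(K\cap\pi';W)\bigr).$$
The isomorphism in Shapiro's lemma for $K\cap\pi'\le K_1$ commutes with the action of π′. Hence
$$\mathcal L(\pi',W)=\mathcal L(\pi_1,\mathrm{Ind}_{\pi'}^{\pi_1}W).\tag{2}$$

Take a finite free resolution $C_*$ of ℤ over $\mathbb ZK_1$. Choose a chain map f lifting the identity of ℤ and satisfying $f(xy)=(t^{-1}xt)f(y)$ for $x\in K_1$ and $y\in C_*$. For a $\pi_1$-module W, the action of $\bar t$ is induced by $u\mapsto t\cdot(u\circ f)$ on $\mathrm{Hom}_{K_1}(C_*,W)$.

In a basis of $C_*$, the diagonal blocks of this map are t times the diagonal entries of f, which lie in $\mathbb ZK_1$. Taking the alternating trace and collecting conjugate terms gives
$$\mathcal L(\pi_1,W)=\sum_{j=1}^{\ell}n_j\,\mathrm{tr}(g_j\mid W).\tag{3}$$
Here the $n_j$ are nonzero integers and the $g_j\in K_1t$ are pairwise nonconjugate in $\pi_1$. Neither depends on W. Since $\mathcal L(\pi_1,\mathbb C)\neq0$, we have ℓ ≥ 1. Put $g=g_1$.

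**Step 2: isolating one conjugacy class.** By (S1), there is a homomorphism q from $\pi_1$ onto a finite group in which q(g) is conjugate to no $q(g_j)$ with j ≥ 2. Put
$$\pi_2=(K_1\cap\ker q)\rtimes\langle g\rangle.$$
This subgroup has finite index in $\pi_1$. Every element of $\pi_2\cap K_1t$ has image q(g). So $\pi_2$ contains no $\pi_1$-conjugate of any $g_j$ with j ≥ 2.

**Step 3: separating two conjugates in homology.** By (S2), a finite index subgroup of $\pi_2$ retracts onto a free group with basis g, k. This free group has an index two subgroup with basis $g,\ kgk^{-1},\ k^2$. Let $\pi_3$ be the preimage of that subgroup under the retraction. There is then a homomorphism
$$a:\pi_3\to\mathbb Z,\qquad a(g)=0,\qquad a(kgk^{-1})=1.$$

For $s\in\mathbb C^\times$, consider the character $s^a$ of $\pi_3$. By (2), (3), Step 2 and the formula for an induced character,
$$\mathcal L(\pi_3,s^a)=n_1R(s),\qquad R(s)=\sum_{\substack{x\pi_3\in\pi_1/\pi_3\\ x^{-1}gx\in\pi_3}}s^{\,a(x^{-1}gx)}.$$
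The Laurent polynomial R has nonnegative coefficients. The cosets of x = 1 and $x=k^{-1}$ contribute the terms 1 and s. So R is not a monomial, and it has a root $s_0\in\mathbb C^\times$. Since R(1) > 0, we have $s_0\ne1$.

**Step 4: the contradiction.** Put $K_3=K\cap\pi_3$ and $\chi_s=s^a|_{K_3}$. The commutator $kgk^{-1}g^{-1}$ lies in $K_3$, and a sends it to 1. So $\chi_s\in Y_{K_3}$ for all s in U = ℂ ∖ {0,1}.

Conjugation by g fixes each $\chi_s$. Since a(g) = 0, its action on $\mathcal H_{\chi_s}$ is the action of $\bar t$ on $H^1(K_3;s^a)$. The other cohomology groups vanish, so
$$\mathrm{tr}(g\mid\mathcal H_{\chi_s})=-n_1R(s)\qquad(s\in U).$$
By (1), the trace of g on $(\mathcal B_{K_3})_{\chi_s}$ vanishes at $s_0$ but not identically on U. So it is not constant.

Let $\widetilde\Gamma'$ be the stabilizer in $\widetilde\Gamma$ of the pair $(K_3,\chi_{-1})$. It contains $\pi_3$. It has finite index, because K has finitely many subgroups of each finite index, and each of these has finitely many characters of order two.

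The group $\Gamma'=\widetilde\Gamma'/K_3$ maps to Γ with finite kernel and finite index image. So if Γ had (V), then Γ′ would too. But Γ′ acts on $\mathcal B_{K_3}$ through $\mathrm{Out}(K_3)$ and fixes $\chi_{-1}$. Lemma 5.1, applied to $\gamma(s)=\chi_s$, would then make the trace constant. ∎

### 5.4. End of the proof

Let 𝒞 be the class of countable groups with no infinite subgroup having (V). It contains the abelian groups and is closed under subgroups, extensions and finite index overgroups. We must show that Out(H) ∈ 𝒞. In each case below, Γ is a subgroup with (V), which we freely replace by finite index subgroups.

**Free groups.** We induct on N, the case N ≤ 1 being clear. By Handel–Mosher [HM], a finitely generated subgroup of Out(F_N) either contains a fully irreducible element or virtually fixes the conjugacy class of a proper nontrivial free factor A. Proposition 5.2 excludes the first case for Γ.

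By induction, we may assume that Γ has trivial image in Out(A) and in Out(F_N/⟨⟨A⟩⟩). Its image in $\mathrm{GL}_N(\mathbb Z)$ then lies in a free abelian group of block unipotent matrices, so it is trivial. The kernel of $\mathrm{Out}(F_N)\to\mathrm{GL}_N(\mathbb Z)$ is residually torsion-free nilpotent [BL], a fact used in the same way in [BW]. Hence Γ is trivial.

**Closed surfaces.** By Ivanov's theorem [Iv], an infinite subgroup of a mapping class group contains a pseudo-Anosov element or virtually fixes a curve. Proposition 5.2, fact (∗) and the free case show that Out(π₁Σ) ∈ 𝒞.

**One-ended or virtually free H.** Apply Lemma 3.3.

**Cubulated H.** We may assume that H is nonelementary. By [Ag] and [HW], it has a characteristic finite index subgroup K that embeds in a right-angled Artin group. Then K is centreless and residually torsion-free nilpotent. Since (V) passes to extensions with finite kernel, Lemma 3.2 reduces us to the case Γ ≤ Out(K).

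Write $K=A_1*\dots*A_p*F_r$ with each $A_i$ one-ended and hyperbolic. We may assume p ≥ 1. By the uniqueness of the Grushko decomposition and the previous cases, we may assume that Γ acts by conjugation on each $A_i$ and has trivial image in $\mathrm{Out}(F_r)$.

The centralizer of $A_1$ in K is trivial. So each element of Γ has a unique representative that is the identity on $A_1$, and this lifts Γ to Aut(K).

The group Γ acts trivially on $\bigoplus_i H_1(A_i;\mathbb Q)$ and on the quotient of $H_1(K;\mathbb Q)$ by this subspace. Its image in $\mathrm{GL}(H_1(K;\mathbb Q))$ is thus torsion-free abelian, hence trivial. So Γ acts unipotently on the Malcev Lie algebra of each quotient of K by a term of its rational lower central series. Its image in the automorphism group of such a quotient is torsion-free nilpotent, hence trivial. These quotients separate the points of K, so Γ is trivial. This proves Theorem B. ∎

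*Proof of Corollary C.* Starkov [St] proved the following. Let Γ be a lattice in a connected semisimple Lie group, and suppose no epimorphism onto a group locally isomorphic to SO(1,n) or SU(1,n) maps Γ to a lattice. Then H¹(Γ;W) = 0 for every finite-dimensional real representation W.

A Kazhdan group L has no such quotient. So the theorem applies to all lattices in L, in particular to all finite index subgroups of Γ. As Γ is finitely generated, it has (V), and Theorem B applies.

A cocycle over L/Γ is cohomologous to one induced from a homomorphism of Γ [Zi, Proposition 4.2.13]. For an infinite Kazhdan group, a cocycle with countable target over a Bernoulli action is cohomologous to a homomorphism [Po]. Over a free ergodic profinite action, it is cohomologous to a cocycle induced from a homomorphism of a finite index subgroup [Io]. In each case the homomorphism has finite image, so the cocycle is finite. ∎
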